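\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Notation}[Thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\VV}{\mathbb V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}
\title{Zeros of Goss zeta functions for non-ordinary curves}
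\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Goss zeta function of a curve over $\FF_q$ with a rational point at infinity, without assuming that the curve is ordinary. We prove Goss's Riemann hypothesis for every such curve and every exponent in an open subset of $\ZZ_p$ of full measure. In addition, we give a negative answer to Thakur's question on nonvanishing at odd negative integers, with examples in every characteristic. For a fixed curve, we show that these odd zeros and the multiple trivial zeros have density zero. Furthermore, we compute a Newton polygon that disproves the formula for the slopes predicted by Kramer-Miller and Upton.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our purpose is to describe the zeros of the characteristic $p$ zeta function of a curve that need not be ordinary. We consider two problems: the Riemann hypothesis proposed by Goss \cite{GossRH}, and the vanishing at negative integers studied by Goss and Thakur \cite{GossZeroes,Thakur}. Both are questions about Newton polygons.

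Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\FF_q$, where $q=p^b$. Let $\infty\in X(\FF_q)$, let $A$ be the ring of functions regular away from $\infty$, and fix a uniformizer $\pi$ at $\infty$. Goss attaches to each nonzero ideal $I\subset A$ an element $[I]$, which is the monic generator when $I$ is principal, and a $1$-unit $\langle I\rangle=\pi^{\deg I}[I]$ (see Section \ref{SecPre}). For $y\in\ZZ_p$, we set
\[
Z_A(y,T)=\sum_{m\geq0}S_m(y)T^m,\qquad S_m(y)=\sum_{\deg I=m}\langle I\rangle^y .
\]
This entire function of $T$ is the Goss zeta function at the point $(T^{-1},-y)$. Its \emph{slopes} are the slopes of its Newton polygon, counted with multiplicity. They are the valuations of its reciprocal zeros.

\subsection{The Riemann hypothesis}

Goss conjectured that, for each $y$, all but finitely many zeros of $Z_A(y,T)$ are simple and are determined by their absolute values \cite{GossRH}. For the affine line, the slopes form a strictly increasing sequence
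\[
\nu_1(y)<\nu_2(y)<\cdots .
\]
This was proved by Wan \cite{Wan} and Diaz-Vargas \cite{DV} for $q=p$, by Poonen for $q=4$, and by Sheats \cite{Sheats} for every $q$. B\"ockle treated a supersingular elliptic curve of class number one \cite{Bockle}, and Qiu considered further rings of class number one \cite{Qiu}. The most general result is due to Kramer-Miller and Upton \cite{KMU}: if $X$ is ordinary, the slopes are $0$, with multiplicity $g$, followed by the $\nu_m(y)$. Our first theorem has no hypothesis on the $p$-rank, the class number or $q$.

\begin{Thm}\label{MainRH}
For every $X$ and $\infty$ as above, there is an open set $\Omega\subset\ZZ_p$ of full Haar measure with the following property. For each $y\in\Omega$ there exists $m_0$ such that, after the $g+m_0$ smallest slopes, the slopes of $Z_A(y,T)$ are exactly
\[
\nu_{m_0+1}(y)<\nu_{m_0+2}(y)<\cdots .
\]
In particular, Goss's Riemann hypothesis holds for every $y\in\Omega$.
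\end{Thm}

For a non-ordinary curve, the leading terms coming from the different ideal classes cancel, and we need to bound this cancellation uniformly in $m$. In Proposition \ref{Comparison} we show that, under a condition on the digits of $y$, the quotient of $S_{g+m}(y)$ by the corresponding coefficient for the affine line is close to a quantity that depends only on a truncation of $y$. In Lemma \ref{Separation} we show that runs of zero digits separate the ideal classes, which keeps this quantity away from zero.

We do not decide the conjecture for $y$ in the null set $\ZZ_p\setminus\Omega$, and we do not consider points at infinity of higher degree.

\subsection{Values at negative integers}

For $j\geq1$, the series
\[
z_A(j,T)=Z_A(j,\pi^{-j}T)=\sum_I[I]^jT^{\deg I}
\]
is a polynomial, and $\zeta_A(-j)=z_A(j,1)$. The integer $j$ is called \emph{even} if $q-1$ divides $j$, and \emph{odd} otherwise. Goss showed that $\zeta_A(-j)=0$ for even $j$ \cite[Section 8.13]{GossBook}. Thakur asked whether $\zeta_A(-j)\neq0$ for odd $j$; see \cite{Thakur} and the formulation in \cite[Section 1.1]{KMU}. Goss expected, moreover, that $z_A(j,T)$ has no zero of absolute value one for odd $j$ \cite[Section 3.3]{GossZeroes}. The nonvanishing is known for class number one \cite{Thakur} and for ordinary curves \cite{KMU}. We show that it fails in every characteristic.

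\begin{Thm}\label{MainOdd}
In each of the following cases, $j$ is odd and $z_A(j,T)=1-T$, so that $\zeta_A(-j)=0$.
\begin{itemize}
\item[(i)] $q=Q^2$ for a prime power $Q\equiv1\pmod 4$, $A=\FF_q[x,w]/(w^2-x^Q+x)$, $\pi=x^{(Q-1)/2}/w$, and $j=2(Q-1)$.
\item[(ii)] $q=4$, $A=\FF_4[x,w]/(w^2+w+x^3+x)$, $\pi=x/w$, and $j=5$.
\end{itemize}
\end{Thm}

Thakur found that the zeros at even integers can be multiple \cite{Thakur}, and Goss conjectured that this happens only for integers of bounded digit sum \cite[Conjecture 1]{GossZeroes}. The proof of Theorem \ref{MainRH} shows that both kinds of extra vanishing are rare.

\begin{Cor}\label{MainDensity}
For every $X$ and $\infty$, the following holds for all $j\geq1$ outside a set of natural density zero: $\zeta_A(-j)\neq0$ if $j$ is odd, and $z_A(j,T)$ has a simple zero at $T=1$ if $j$ is even.
\end{Cor}

\subsection{Exceptional exponents}

Kramer-Miller and Upton predicted that, for a non-ordinary curve and every $y$, the slopes consist of the $\nu_m(y)$ together with $g$ numbers that do not exceed $\nu_1(y)$ \cite[Section 1.2.1]{KMU}. This is false, even up to finitely many slopes. Hence, the formula in Theorem \ref{MainRH} does not extend to all of $\ZZ_p$.

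\begin{Thm}\label{MainExceptional}
Let $A=\FF_4[x,w]/(w^2+w+x^3)$ and $\pi=x/w$. The slopes of $Z_A(-3,T)$ are $21$, $21$, and $9\cdot4^{m}-3$ for $m\geq2$, while $\nu_m(-3)=3\cdot4^m-3$ for $m\geq1$. In particular, the two lists have no element in common.
\end{Thm}

\section{Preliminaries}\label{SecPre}

We collect here what we use about powers of ideals, power sums, and $L$-functions modulo $p$. We refer to \cite[Chapter 8]{GossBook} for the general theory.

\subsection{Powers of ideals}

Let $K$ be the fraction field of $A$, let $K_\infty=\FF_q((\pi))$, and let $h$ be the class number of $A$. We extend the valuation $v$, with $v(\pi)=1$, to an algebraic closure of $K_\infty$, and we write $\deg=-v$. An element $a\in K_\infty^\times$ is \emph{monic} if $\pi^{\deg a}a$ is a $1$-unit.

Let $h_p$ be the $p$-part of $h$, and let $\LL=\FF_q((\pi^{1/h_p}))$. If $I$ is a nonzero ideal and $a$ is the monic generator of $I^h$, then $\langle I\rangle\in\LL$ is the unique $1$-unit whose $h$-th power is $\pi^{\deg a}a$. We set $[I]=\pi^{-\deg I}\langle I\rangle$. This symbol is multiplicative and $[I]^h=a$. Therefore, $[I]$ is integral over $A$, and $[I]\in K$ if and only if $I$ is principal. The field $\VV\subset\LL$ generated over $K$ by all $[I]$ has degree at most $h$. For every $1$-unit $u\in\LL$, we have
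\begin{equation}\label{EqUnit}
v(u^{z}-1)\geq p^N/h\qquad\text{if }z\in p^N\ZZ_p .
\end{equation}

\subsection{Digits and power sums}

Write $y=\sum y_ip^i$ with $0\leq y_i<p$. The \emph{terms} of $y$ form the multiset that contains $y_i$ copies of $p^i$ for each $i$. The \emph{type} of $p^i$ is the class of $i$ in $\ZZ/b\ZZ$, and $s_t(y)$ denotes the number of terms of type $t$. We write $y\bmod p^N$ for the least non-negative residue.

Let $\bk=(k_1,\ldots,k_m)\in\NN^m$ and $|\bk|=\sum k_l$. By Lucas's theorem, the multinomial coefficient $\binom{y}{\bk}$ factors modulo $p$ as a product over the digits. It is nonzero if and only if the disjoint union of the terms of the $k_l$ is contained in the terms of $y$. Let $\cU_m(y)$ be the set of such $\bk$ in which every $k_l$ is a positive multiple of $q-1$. The sum $\sum_{x\in\FF_q}x^k$ is $-1$ if $k$ is a positive multiple of $q-1$, and $0$ otherwise. Thus,
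\begin{equation}\label{EqExpand}
\sum_{x\in\FF_q^m}\Big(u+\sum_{l=1}^m x_lu_l\Big)^y
=(-1)^m\sum_{\bk\in\cU_m(y)}\binom{y}{\bk}u^{y-|\bk|}\prod_{l=1}^m u_l^{k_l}
\end{equation}
whenever $u$ is a $1$-unit and all $v(u_l)>0$. We set
\[
\wt(\bk)=\sum_{l=1}^m(m+1-l)k_l=\sum_{l=1}^m(k_1+\cdots+k_l),
\qquad W_m(y)=\min_{\bk\in\cU_m(y)}\wt(\bk),
\]
where the minimum of the empty set is $\infty$. By \eqref{EqExpand}, the coefficients for the ring $\FF_q[1/\pi]$ are
\begin{equation}\label{EqLine}
S^0_m(y)=(-1)^m\sum_{\bk\in\cU_m(y)}\binom{y}{\bk}\pi^{\wt(\bk)} .
\end{equation}

\begin{Thm}[{Sheats \cite[Theorem 1.4 and Section 2]{Sheats}}]\label{ThmSheats}
For all $y\in\ZZ_p$ and $m\geq0$, we have $v(S_m^0(y))=W_m(y)$. The differences $\nu_m(y)=W_m(y)-W_{m-1}(y)$ are strictly increasing as long as $W_m(y)<\infty$. If $y\notin\NN$, then $W_m(y)<\infty$ for every $m$.
\end{Thm}

We put $\nu_m(y)=\infty$ if $W_m(y)=\infty$, and we omit these values from lists of slopes. Note that $\nu_m(y)\geq m$, and that each finite $\nu_m(y)$ is a multiple of $q-1$.

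\subsection{Ideal classes}

Let $c$ be an ideal class, represented by an ideal $\fc$. The nonzero elements of the $\FF_q$-space $[\fc]\fc^{-1}\subset\VV$ are the scalar multiples of the $[I]$, for $I\subset A$ in the class $c$. Its elements of degree at most $m$ correspond to the global sections of a line bundle of degree $m$ on $X$. By Riemann--Roch, it has a basis $a_{c,1},a_{c,2},\ldots$ of elements of the form $[I]$, with strictly increasing degrees, such that
\[
\deg a_{c,l}\leq g+l-1,\quad\text{with equality if }l>g .
\]
We fix such bases and set $u_{c,l}=\pi^{g+l-1}a_{c,l}$. Then $v(u_{c,l})\geq0$, and $u_{c,l}$ is a $1$-unit for $l>g$.

\begin{Lemma}\label{ClassSum}
Let $y\in\ZZ_p$.
\begin{itemize}
\item[(i)] For $m\geq g$,
\[
S_{g+m}(y)=(-1)^m\sum_c\sum_{\bk\in\cU_m(y)}\binom{y}{\bk}\pi^{\wt(\bk)}
u_{c,m+1}^{\,y-|\bk|}\prod_{l=1}^m u_{c,l}^{k_l}.
\]
\item[(ii)] If $\cU_1(y)=\emptyset$, then $S_m(y)=0$ for every $m>g$.
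\end{itemize}
\end{Lemma}
\begin{proof}
The elements $[I]$ in the class $c$ with the same degree as $a_{c,n+1}$ are the sums $a_{c,n+1}+\sum_{l\leq n}x_la_{c,l}$, for $x\in\FF_q^n$. Part (i) follows from \eqref{EqExpand} with $n=m$. In (ii), a degree greater than $g$ forces $n\geq1$. Then $\cU_n(y)$ is empty, and \eqref{EqExpand} vanishes.
\end{proof}

\subsection{A trace formula}

For $f=\sum f_ix^i\in\FF_q[x]$, we set
\[
L(f,T)=\prod_P\Big(1-T^{\deg P}\prod_{P(\alpha)=0}f(\alpha)\Big)^{-1}\in\FF_q[[T]],
\]
where $P$ runs over the monic irreducible polynomials. Dwork's trace formula modulo $p$ states that
\begin{equation}\label{EqTrace}
L(f,T)=\det\Big(1-T\,(f_{qi-i'})_{1\leq i,i'\leq\deg f/(q-1)}\Big).
\end{equation}
See \cite{Anderson} for an elementary treatment. We need this formula only in Section \ref{SecOdd}.

\section{Comparison with the affine line}

In this section we compare $S_{g+m}(y)$ with $S^0_m(y)$. We first show that, if $\bk$ has nearly minimal weight, then each of its first entries has $p-1$ terms of every type. The linear map $E$ below is due to Sheats \cite[Section 3]{Sheats}. Related minimization problems arise from the determinants in \cite{KMU}, and Luo and Hu use submodularity to solve such a problem for Pellarin $L$-series over a polynomial ring \cite[Section 5]{LuoHu}.

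\subsection{Chains and cuts}

\begin{Notation}
In this section $y\in\ZZ_p$ is fixed. Vectors are indexed by $\ZZ/b\ZZ$ and compared coordinatewise, $\one=(1,\ldots,1)$, and $\wedge$ and $\vee$ denote the coordinatewise minimum and maximum.
\end{Notation}

Define $E\colon\RR^b\to\RR^b$ by $(Ee)_t=pe_{t+1}-e_t$. Then $E\one=(p-1)\one$ and
\[
(E^{-1}s)_t=\frac1{q-1}\sum_{i=0}^{b-1}p^is_{t+i}.
\]
For $k\in\NN$, let $s(k)=(s_t(k))_t$ and $e(k)=E^{-1}s(k)$. We have $p^t(q-1)e_t(k)\equiv k\pmod{q-1}$. Hence, $k$ is a positive multiple of $q-1$ if and only if $e(k)\in\ZZ^b$ and $e(k)\geq\one$.

Let $D_t(s)$ be the sum of the $s$ smallest terms of $y$ of type $t$. We take $D_t(s)=0$ for $s\leq0$ and $D_t(s)=\infty$ for $s>s_t(y)$. This function is convex on $\ZZ$, so
\begin{equation}\label{EqConvex}
D_t(\gamma)+D_t(\delta)\leq D_t(\alpha)+D_t(\beta)
\end{equation}
if $\gamma+\delta=\alpha+\beta$ and $\gamma,\delta$ lie between $\alpha$ and $\beta$. For $e\in\ZZ^b$, we set
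\[
C(e)=\sum_tD_t\big((Ee)_t\big).
\]

\begin{Lemma}\label{Submodular}
For $e,f\in\ZZ^b$, we have $C(e\wedge f)+C(e\vee f)\leq C(e)+C(f)$.
\end{Lemma}
\begin{proof}
We compare the summands of index $t$. They agree unless $e_t-f_t$ and $e_{t+1}-f_{t+1}$ have opposite signs. Suppose that $e_t<f_t$ and $e_{t+1}>f_{t+1}$. Then $pf_{t+1}-e_t$ and $pe_{t+1}-f_t$ lie between $(Ef)_t$ and $(Ee)_t$, and \eqref{EqConvex} applies. The other case is symmetric.
\end{proof}

\begin{Def}
A \emph{chain} of length $m$ is a sequence $e^1,\ldots,e^m\in\ZZ^b$ such that $e^l\geq e^{l-1}+\one$ for all $l$, where $e^0=0$. Its \emph{cost} is $\sum_lC(e^l)$.
\end{Def}

Each $\bk\in\cU_m(y)$ gives the chain $e^l=e(k_1+\cdots+k_l)$, and
\begin{equation}\label{EqPartial}
k_1+\cdots+k_l\geq C(e^l).
\end{equation}

\begin{Lemma}\label{Relax}
$W_m(y)$ is the minimal cost of a chain of length $m$.
\end{Lemma}
\begin{proof}
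By \eqref{EqPartial}, the minimal cost is at most $W_m(y)$, so we may assume that it is finite. Among the chains of minimal cost, choose one for which the sum of all coordinates is smallest. Fix $l$, and write $e=e^{l-1}$ and $d=e^l-e^{l-1}$. We claim that $Ed\geq0$.

Let $f_t=\min_{i\geq0}p^id_{t+i}$. Then $\one\leq f\leq d$ and $f_t=\min(d_t,pf_{t+1})$. For each $t$, either $(Ef)_t=0$, or
\[
0<(Ef)_t=pf_{t+1}-d_t\leq(Ed)_t .
\]
In both cases $(Ef)_t$ lies between $0$ and $(Ed)_t$. By \eqref{EqConvex},
\[
C(e+f)+C(e+d-f)\leq C(e)+C(e+d).
\]
We also have $C(e+d-f)\geq C(e)$. This is clear for $l=1$, and for $l>1$ it holds because replacing $e^{l-1}$ by $e+d-f$ gives a chain. Therefore, $C(e+f)\leq C(e^l)$. Replacing $e^l$ by $e+f$ gives another chain of minimal cost, so $f=d$ by our choice. Since $Ef\geq0$, the claim follows.

We can now define $\bk$ by letting $k_1+\cdots+k_l$ be the sum, over all $t$, of the $(Ee^l)_t$ smallest terms of type $t$. Then $e(k_l)=e^l-e^{l-1}$, so $\bk\in\cU_m(y)$. Its weight is the cost of the chain.
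\end{proof}

\begin{Def}
Let $t\in\ZZ/b\ZZ$, $N\in\NN$ and $j=y\bmod p^N$. We say that $N$ is a \emph{$t$-cut} of $y$ if $y_N=y_{N+1}=0$ and $e_t(j)$ is a minimal coordinate of $e(j)$. The \emph{height} of the cut is $\lfloor e_t(j)\rfloor$.
\end{Def}

\begin{Lemma}\label{Cut}
Let $N$ be a $t$-cut of height $r$. Then $W_r(y)<2p^N$. Moreover, if $1\leq n\leq r\leq m$ and $\bk\in\cU_m(y)$ satisfies $e_t(k_1+\cdots+k_n)\neq n$, then
\[
\wt(\bk)\geq W_m(y)+p^N .
\]
\end{Lemma}
\begin{proof}
Let $j=y\bmod p^N$. The vectors $f^l=\lfloor e(j)\rfloor-(r-l)\one$, for $1\leq l\leq r$, form a chain. For every type $u$, the integer $(Ef^r)_u$ is less than $(Ee(j))_u+1=s_u(j)+1$. Hence,
\[
(Ef^l)_u\leq s_u(j)-(p-1)(r-l).
\]
At most $(p-1)(r-l)$ terms of $j$ of type $u$ are greater than or equal to $p^Nq^{l-r}$. Thus, $C(f^l)$ is a sum of terms of $y$ smaller than $p^Nq^{l-r}$, and so $C(f^l)<p^Nq^{l-r}$. The cost of this chain is then less than $2p^N$. The first claim follows from Lemma \ref{Relax}.

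Let $(e^l)$ be the chain of $\bk$. We have $e^n_t\geq n+1$, so $e^r_t\geq r+1>e_t(j)$. Since $E^{-1}$ has positive entries, some coordinate of $E(e^r\vee f^r)$ exceeds the corresponding coordinate of $s(j)$. As $y_N=y_{N+1}=0$, we obtain $C(e^r\vee f^r)\geq p^{N+2}$. By Lemma \ref{Submodular},
\[
\sum_{l\leq r}C(e^l\wedge f^l)\leq\sum_{l\leq r}C(e^l)+2p^N-p^{N+2}\leq\sum_{l\leq r}C(e^l)-p^N .
\]
Therefore, the chain $e^1\wedge f^1,\ldots,e^r\wedge f^r,e^{r+1},\ldots,e^m$ has cost at most $\wt(\bk)-p^N$. We conclude by Lemma \ref{Relax}.
\end{proof}

\subsection{The contribution of the curve}

\begin{Def}
For $j\geq1$, let $n(j)=\lceil\max_ts_t(j)/(p-1)\rceil$. Let $\cB(j)$ be the set of tuples $\bk=(k_1,\ldots,k_{n(j)})$ whose terms partition the terms of $j$, and which satisfy
\[
s_t(k_1+\cdots+k_l)=\min\big((p-1)l,\;s_t(j)\big)\quad\text{for all }l\text{ and }t.
\]
We extend these tuples by zeros when needed. We define
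\[
\Theta_c(j)=\sum_{\bk\in\cB(j)}\binom{j}{\bk}\prod_la_{c,l}^{k_l},\qquad
\Theta^0(j)=\sum_{\bk\in\cB(j)}\binom{j}{\bk}\prod_l\pi^{-(g+l-1)k_l},
\]
and $\Theta(j)=\sum_c\Theta_c(j)$.
\end{Def}

\begin{Lemma}\label{ThetaNonzero}
The elements $\Theta_c(j)$ and $\Theta^0(j)$ are nonzero. The quotient $R(j)=\Theta(j)/\Theta^0(j)$ satisfies $v(R(j))\geq0$.
\end{Lemma}
\begin{proof}
Let $n=n(j)$. For any numbers $d_1<\cdots<d_n$ and $\bk\in\cB(j)$,
\[
\sum_ld_lk_l=d_nj-\sum_{l<n}(d_{l+1}-d_l)(k_1+\cdots+k_l).
\]
The element of $\cB(j)$ that uses the terms of each type in increasing order minimizes all partial sums at once. It is therefore the only maximizer of $\sum d_lk_l$. Hence, each of $\Theta_c(j)$ and $\Theta^0(j)$ has a unique summand of largest degree. Finally, $\deg\Theta_c(j)\leq\deg\Theta^0(j)$ because $\deg a_{c,l}\leq g+l-1$.
\end{proof}

\begin{Prop}\label{Comparison}
Suppose that $j=y\bmod p^N$ is positive and that $s_t(j)\geq(p-1)g$ for all $t$. Suppose also that, for each $t$, there is a $t$-cut $N_t\geq N$ of height $r_t\geq n(j)$. Then, for every $m\geq\max_tr_t$,
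\[
v\big(S_{g+m}(y)-R(j)S^0_m(y)\big)\geq W_m(y)+\frac{p^N}{2h}.
\]
\end{Prop}
\begin{proof}
Let $n=n(j)$, so that $m\geq n\geq g$. By Lemma \ref{ClassSum}(i) and \eqref{EqLine}, we may assume that $\cU_m(y)$ is not empty. We write $\equiv$ for equality up to an element of valuation at least $W_m(y)+p^N/(2h)$.

For $\bk\in\cU_m(y)$, write $\bk=\bk'+\bk''$ with $k_l'=k_l\bmod p^N$. We call $\bk$ \emph{good} if
\[
e(k_1+\cdots+k_n)=n\one\qquad\text{and}\qquad\bk'\in\cB(j).
\]
If the first condition fails, then $\wt(\bk)\geq W_m(y)+p^N$ by Lemma \ref{Cut}.

Suppose that the first condition holds and the second fails. For $l\leq n$, we have $e(k_1+\cdots+k_l)=l\one$, so $k_1+\cdots+k_l$ has $(p-1)l$ terms of each type. For some $l\leq n$ and some $t$, we must then have
\[
s_t(k_1'+\cdots+k_l')<\min\big((p-1)l,\;s_t(j)\big).
\]
Thus, $k_1+\cdots+k_l$ contains a term of type $t$ that is at least $p^N$, and it omits one that is at most $p^{N-1}$. The two sides of \eqref{EqPartial} then differ by at least $p^N/2$. By Lemma \ref{Relax}, $\wt(\bk)\geq W_m(y)+p^N/2$.

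It follows that we may restrict the sums in Lemma \ref{ClassSum}(i) and \eqref{EqLine} to good tuples. The vectors $s(k'_l)$ are the same for all $\bk'\in\cB(j)$. Hence, whether $\bk'+\bk''$ is a good element of $\cU_m(y)$ does not depend on the choice of $\bk'\in\cB(j)$. The good tuples therefore form a product $\cB(j)\times\mathcal C$, where $\mathcal C$ is a set of tuples $\bk''$. By Lucas's theorem,
\[
\binom{y}{\bk}=\binom{j}{\bk'}\binom{y-j}{\bk''}\quad\text{in }\FF_p .
\]

Let $\bk$ be good. For $l\leq g$, the entry $k'_l$ already has $p-1$ terms of each type, so $k''_l=0$. For $l>g$, the element $u_{c,l}$ is a $1$-unit. The exponents $k_l''$ and $y-|\bk|$ are divisible by $p^N$. By \eqref{EqUnit},
\[
\pi^{\wt(\bk)}u_{c,m+1}^{\,y-|\bk|}\prod_lu_{c,l}^{k_l}
\equiv\pi^{\wt(\bk)}\prod_lu_{c,l}^{k'_l}
=\pi^{\wt(\bk'')+(g+m)j}\prod_la_{c,l}^{k'_l}.
\]
We obtain $S_{g+m}(y)\equiv\Lambda\,\Theta(j)$ and $S^0_m(y)\equiv\Lambda\,\Theta^0(j)$, with the same factor
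\[
\Lambda=(-1)^m\pi^{(g+m)j}\sum_{\bk''\in\mathcal C}\binom{y-j}{\bk''}\pi^{\wt(\bk'')}.
\]
Since $v(R(j))\geq0$, we may multiply the second congruence by $R(j)$, and the result follows.
\end{proof}

\section{The Riemann hypothesis for almost all exponents}

In this section we show that, for almost every $y$, there is a truncation $j$ for which $R(j)$ dominates the error in Proposition \ref{Comparison}.

\subsection{Separation of the ideal classes}

Let $F(d)\subset\VV$ be the $\FF_q$-span of the $[I]$ with $I\subset A$ and $\deg I\leq d$. Every conjugate of $[I]$ over $K$ has valuation $-\deg I$. A nonzero $f\in F(d)$ is integral over $A$, so its norm from $\VV$ to $K$ has valuation at most $0$. This norm is the product of $f$ and at most $h-1$ conjugates, each of valuation at least $-d$. Therefore,
\begin{equation}\label{EqLiouville}
-d\leq v(f)\leq(h-1)d\qquad\text{for }0\neq f\in F(d).
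\end{equation}

\begin{Lemma}\label{Separation}
Let $y\in\ZZ_p$ and $0=N_0<N_1<\cdots<N_h$. Set
\[
J_i=y\bmod q^{N_i},\qquad j_i=(J_{i+1}-J_i)/q^{N_i},\qquad H=g+N_h .
\]
Suppose that $j=J_h$ is positive, and that
\begin{itemize}
\item[(i)] $2h^2HJ_i<q^{N_i}$ for $1\leq i\leq h$;
\item[(ii)] $\gcd(j_i,h)=1$ for $1\leq i<h$.
\end{itemize}
Then $v(R(j))<q^{N_h}/(2h)$.
\end{Lemma}
\begin{proof}
Consider the $\FF_q$-linear map
\[
\mu\colon\bigotimes_{i=0}^{h-1}F(Hj_i)\longrightarrow\LL,\qquad
f_0\otimes\cdots\otimes f_{h-1}\longmapsto\prod_if_i^{\,q^{N_i}}.
\]
We claim that $\mu$ is injective. Since $\LL$ has residue field $\FF_q$, each $F(Hj_i)$ has a basis whose elements have distinct valuations. These valuations belong to $\frac1h\ZZ$, and by \eqref{EqLiouville} they lie in an interval of length $hHj_i$. Take two different tensor products of basis elements, and let $i$ be the last position where they differ. The valuations of their images differ by at least
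\[
\frac{q^{N_i}}{h}-\sum_{i'<i}q^{N_{i'}}hHj_{i'}=\frac{q^{N_i}}h-hHJ_i>0 .
\]
This proves the claim.

For $\bk\in\cB(j)$, write $k_l=\sum_iq^{N_i}k_{l,i}$ with $0\leq k_{l,i}<q^{N_{i+1}-N_i}$, so that $\sum_lk_{l,i}=j_i$. We set
\[
\theta_c=\sum_{\bk\in\cB(j)}\binom{j}{\bk}\bigotimes_{i=0}^{h-1}\Big(\prod_la_{c,l}^{k_{l,i}}\Big).
\]
As $n(j)\leq N_h$, the factor in position $i$ belongs to $F(Hj_i)$. It also belongs to the line $K[\fc]^{j_i}$, where $\fc$ represents $c$. We have $\mu(\theta_c)=\Theta_c(j)$, so $\theta_c\neq0$ by Lemma \ref{ThetaNonzero}.

Let $c_0$ be the principal class, and let $\fc_1,\ldots,\fc_{h-1}$ represent the other classes. By (ii), $[\fc_i]^{j_i}\notin K$. We can thus choose $K$-linear maps $\lambda_i\colon\VV\to K\subset\VV$ with $\lambda_i(1)=1$ and $\lambda_i([\fc_i]^{j_i})=0$. The endomorphism $\mathrm{id}\otimes\lambda_1\otimes\cdots\otimes\lambda_{h-1}$ of the $h$-th tensor power of $\VV$ over $\FF_q$ fixes $\theta_{c_0}$ and kills every other $\theta_c$. Hence, $\sum_c\theta_c\neq0$, and so $\Theta(j)\neq0$.

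Finally, $\Theta(j)\in F(Hj)$ and $v(\Theta^0(j))\geq-Hj$. By \eqref{EqLiouville} and (i),
\[
v(R(j))\leq hHj<q^{N_h}/(2h).\qedhere
\]
\end{proof}

\subsection{Digits of a random exponent}

With respect to the Haar probability measure on $\ZZ_p$, the digits of $y$ in base $p$, or in base $q$, are independent and uniformly distributed.

\begin{Lemma}\label{Gaps}
For almost every $y$, there are infinitely many $N$ such that
\[
v\big(R(y\bmod q^N)\big)<q^N/(2h).
\]
\end{Lemma}
\begin{proof}
We use digits in base $q$. Let $\kappa=2h^2(h+2)$. For an integer $M$, let $G$ be the least integer with $q^G\geq\kappa M$. We take $M$ so large that $M\geq g$ and $G+h<M/2$.

For $1\leq i\leq h$, consider the interval of positions $I_i=[iM,(i+1)M)$. We say that one of its last $\lfloor M/2\rfloor$ positions is \emph{marked} if its digit is $1$ and the $G$ preceding digits are $0$. The expected number of marked positions in $I_i$ is $\eta=\lfloor M/2\rfloor q^{-G-1}$, and $1/(3q^2\kappa)\leq\eta\leq1$. Two positions at distance at most $G$ cannot both be marked, and two positions at a greater distance are marked independently. By inclusion--exclusion, $I_i$ contains a marked position with probability at least $\eta-\eta^2/2\geq\eta/2$. These $h$ events are independent.

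Suppose that they all occur, and let $N_i$ be the first marked position of $I_i$. In the notation of Lemma \ref{Separation}, we have $H\leq(h+2)M$ and $J_i<q^{N_i-G}$. Thus, condition (i) of that lemma holds.

The markings do not involve the first $h$ digits of any interval. Let $1\leq i<h$. As the first $h$ digits of $I_{i+1}$ vary, $j_i$ runs through an arithmetic progression of length $q^h\geq h$ whose difference is a power of $q$, and the other $j_{i'}$ do not change. In addition, $j_i\equiv1\pmod q$. Hence, some choice of these digits gives $\gcd(j_i,h)=1$.

We conclude that (i) and (ii) hold on an event of probability at least $(6q^2\kappa)^{-h}q^{-h^2}$, which depends only on the digits in $[M,(h+1)M)$. For $M=(h+1)^k$, these events are independent. By the second Borel--Cantelli lemma, infinitely many of them occur almost surely, and Lemma \ref{Separation} applies.
\end{proof}

\begin{Lemma}\label{ManyCuts}
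For almost every $y$ and every $t$, we have $s_t(y)=\infty$, and $y$ has infinitely many $t$-cuts. Their heights tend to infinity.
\end{Lemma}
\begin{proof}
The first claim is clear, and it implies the claim about heights. The numbers $s_u(y\bmod q^k)$, for $u\in\ZZ/b\ZZ$, are independent and identically distributed. The distribution of $e(y\bmod q^k)$ is then invariant under cyclic shifts, so its coordinate $t$ is minimal with probability at least $1/b$. Hence, $bk$ is a $t$-cut with probability at least $1/(bp^2)$.

The event that this happens for infinitely many $k$ therefore has positive probability. It is invariant under permutations of finitely many digits in base $q$. By the Hewitt--Savage zero-one law \cite{HS}, it has probability one.
\end{proof}

\subsection{Newton polygons}

\begin{Prop}\label{Polygon}
For almost every $y$, there are a ball $B\subset\ZZ_p$ containing $y$ and integers $m_0$ and $\lambda$ with the following property. For every $y'\in B$, the slopes of $Z_A(y',T)$ consist of
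\begin{itemize}
\item[(i)] $g+m_0$ numbers that are at most $\lambda$ and less than $\nu_{m_0+1}(y')$, and
\item[(ii)] the numbers $\nu_m(y')$ for $m>m_0$.
\end{itemize}
\end{Prop}
\begin{proof}
By Lemmas \ref{Gaps} and \ref{ManyCuts}, for almost every $y$ we can choose $N$, $j=y\bmod p^N$, and cuts $N_t$ of heights $r_t$ as in Proposition \ref{Comparison}, such that
\[
\rho=v(R(j))<p^N/(2h).
\]
Let $m_1=\max_tr_t$ and $N'=2+\max_tN_t$. The same choices work for every $y'\in y+p^{N'}\ZZ_p$. For such $y'$, Proposition \ref{Comparison} and Theorem \ref{ThmSheats} give
\begin{equation}\label{EqValuation}
v(S_{g+m}(y'))=W_m(y')+\rho\qquad\text{for all }m\geq m_1 .
\end{equation}
Moreover, $W_{m_1}(y')<2p^{N'}$ by Lemma \ref{Cut}.

Fix $m_0\geq\max(m_1,2p^{N'}+\rho)$. Since $y\notin\NN$, there exists $\bk\in\cU_{m_0}(y)$. Let $B\subset y+p^{N'}\ZZ_p$ be a ball around $y$ so small that $\bk\in\cU_{m_0}(y')$ for all $y'\in B$. We take $\lambda\geq\wt(\bk)+\rho$.

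Fix $y'\in B$, which we omit from the notation. We claim that $(g+m_0,W_{m_0}+\rho)$ is a vertex of the Newton polygon. We have
\[
W_{m_0}+\rho=(W_{m_1}+\rho)+\nu_{m_1+1}+\cdots+\nu_{m_0}.
\]
Each of these $m_0-m_1+1$ summands is less than $\nu_{m_0+1}$, because $\nu_{m_0+1}>m_0$. All coefficients $S_i$ have non-negative valuation. Thus, for $i<g+m_1$, the segment from $(i,v(S_i))$ to our point has slope less than $\nu_{m_0+1}$. The same holds for $g+m_1\leq i<g+m_0$ by \eqref{EqValuation}.

By \eqref{EqValuation}, the subsequent points form a convex polygon with slopes $\nu_m$, for $m>m_0$. This proves the claim and gives (ii). The first $g+m_0$ slopes are non-negative, and their sum is $W_{m_0}+\rho\leq\lambda$. This gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainRH}]
We take $\Omega$ to be the union of the balls in Proposition \ref{Polygon}. A slope of multiplicity one corresponds to a simple zero that is the only zero of its absolute value.
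\end{proof}

\begin{Rem}
The zeros given by Proposition \ref{Polygon}(ii) belong to $\LL$, because they come from segments of length one. If $p\nmid h$, they belong to $K_\infty$.
\end{Rem}

\begin{proof}[Proof of Corollary \ref{MainDensity}]
The order of $z_A(j,T)$ at $T=1$ is at most the multiplicity of $j$ as a slope of $Z_A(j,T)$. Let $B$ and $\lambda$ be as in Proposition \ref{Polygon}, and let $j\in B$ be an integer greater than $\lambda$. Then this multiplicity is at most one. It is zero if $j$ is odd, since $q-1$ divides every finite $\nu_m(j)$. As $z_A(j,1)=0$ for even $j$, the conclusion holds for all but finitely many positive integers in $B$.

Finitely many such balls cover a set of measure arbitrarily close to one. The natural density of the integers in a finite union of balls is the measure of that union, and the result follows.
\end{proof}

\section{Zeros at odd negative integers}\label{SecOdd}

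In this section we prove Theorem \ref{MainOdd}. In odd characteristic, we use automorphisms of the curve to show that the coefficients of $z_A(j,T)$ are constants. We then compute them at one point.

\subsection{Odd characteristic}

\begin{Notation}
Let $Q\equiv1\pmod4$ be a prime power and $q=Q^2$. Let $X$ be the curve $w^2=x^Q-x$, whose genus $g=(Q-1)/2$ is divisible by $2$. We have $\deg x=2$ and $\deg w=Q$, and both functions are monic for $\pi=x^g/w$. We set $j=2(Q-1)$. We denote by $\phi$ the $q$-th power Frobenius on points, and by $\iota$ the hyperelliptic involution.
\end{Notation}

The functions $\ell_P$ in the next proof are those used by Duursma and Lee to compute pairings on these curves \cite{DL}.

\begin{Lemma}\label{Generators}
Let $\fp$ be a maximal ideal of $A$. Then $\fp^{Q-1}$ is principal, and the value of $[\fp]^j\in A$ at the point $(0,0)$ is $\prod\alpha^{Q-1}$, where the product runs over the geometric points $(\alpha,\beta)$ of $\fp$.
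\end{Lemma}
\begin{proof}
For $P=(\alpha,\beta)$, let $\ell_P=(x-\alpha^Q)^{g+1}+\beta^Qw$. Since $\beta^{2Q}=\alpha^q-\alpha^Q$, its norm to the $x$-line is
\[
(x-\alpha^Q)^{Q+1}-\beta^{2Q}(x^Q-x)=(x-\alpha)^Q(x-\alpha^q).
\]
If $\beta\neq0$, then $\ell_P(\iota P)=-2\beta^{Q+1}$ and $\ell_P(\phi P)=2\beta^{q+Q}$ are nonzero. Hence,
\[
\Div\ell_P=Q(P)+(\iota\phi P)-(Q+1)(\infty).
\]
This also holds if $\beta=0$, since then $\ell_P=(x-\alpha)^{g+1}$. The monic function $f_P=\ell_P/(x-\alpha^q)$ thus has divisor $Q(P)-(\phi P)-(Q-1)(\infty)$. The product of the $f_P$ over the points of $\fp$ is defined over $\FF_q$, and it is the monic generator of $\fp^{Q-1}$.

If $\alpha\neq0$, then $f_P(0,0)^2=\alpha^{Q(Q+1)-2q}=\alpha^{Q-q}$. The formula follows because $\prod\alpha^q=\prod\alpha$. If $\alpha=0$, both sides of the formula vanish.
\end{proof}

\begin{Lemma}\label{Constant}
$z_A(j,T)\in\FF_q[T]$.
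\end{Lemma}
\begin{proof}
Since $0<j<q-1$, the set $\cU_1(j)$ is empty. By Lemma \ref{ClassSum}(ii), $z_A(j,T)$ has degree at most $g$. By Lemma \ref{Generators}, its coefficients are elements of $A$, and their degrees are at most $gj$.

Let $\Gamma$ be the group of automorphisms
\[
(x,w)\mapsto(\epsilon^2x+s,\;\epsilon w),\qquad\epsilon^j=1,\quad s\in\FF_Q .
\]
It has order $Qj$, and it is defined over $\FF_q$ because $j$ divides $q-1$. Each $\gamma\in\Gamma$ multiplies $\pi$ by $\epsilon^{2g-1}$ times a $1$-unit. It therefore sends monic elements of degree divisible by $j$ to monic elements, and so $\gamma([I]^j)=[\gamma I]^j$. It follows that the coefficients of $z_A(j,T)$ are $\Gamma$-invariant. A nonconstant invariant $a\in A$ has
\[
\deg a=[K:\FF_q(a)]\geq|\Gamma|=Qj>gj,
\]
so the coefficients are constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainOdd}(i)]
By Lemma \ref{Constant}, we may evaluate the Euler product of $z_A(j,T)$ at $(0,0)$. We use Lemma \ref{Generators} and group the primes of $A$ over each prime of $\FF_q[x]$. This gives
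\[
z_A(j,T)=L(x^{Q-1},T)\,L(f,T),\qquad f=x^{Q-1}(x^Q-x)^{(q-1)/2}.
\]
The first factor is $1$ by \eqref{EqTrace}, since $Q-1<q-1$.

Let $u=x^{Q-1}$. As $(q-1)/2=(Q-1)(g+1)=gQ+g$, we have
\[
f=u^{g+2}(u-1)^{gQ+g}.
\]
The matrix in \eqref{EqTrace} has size $g$. It is diagonal, because $f_{qi-i'}\neq0$ forces $i\equiv i'\pmod{Q-1}$. Its $i$-th diagonal entry is the coefficient of $u^{(Q+1)i}$ in $f$. Up to sign, Lucas's theorem shows that this coefficient is
\[
\binom{gQ+g}{(i-1)Q+(g+i-1)}=\binom{g}{i-1}\binom{g}{g+i-1}\quad\text{in }\FF_p .
\]
It vanishes for $2\leq i\leq g$. For $i=1$, the entry is $(-1)^{gQ}=1$. Hence, $L(f,T)=1-T$.
\end{proof}

\subsection{Characteristic two}

\begin{proof}[Proof of Theorem \ref{MainOdd}(ii)]
The terms of $5$ are $1$ and $4$, so $\cU_1(5)$ is empty. By Lemma \ref{ClassSum}(ii), only ideals of degree at most one contribute to $z_A(5,T)$. The affine $\FF_4$-points of $w^2+w=x^3+x$ are the four points with $x,w\in\FF_2$.

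The monic function $f=xw+w+x$ has norm $x^5$ to the $x$-line, and it does not vanish at $(0,1)$. It therefore generates the fifth power of the ideal of $(0,0)$. The automorphism $(x,w)\mapsto(x+1,w+x)$ permutes the four points cyclically. The orbit of $f$ consists of the monic functions
\[
xw+w+x,\qquad xw+x^2+x+1,\qquad xw+w+1,\qquad xw+x^2+1 .
\]
Their sum is $1$. Hence, $z_A(5,T)=1+T=1-T$.
\end{proof}

\begin{Rem}
Replacing $\pi$ by $\epsilon\pi$, with $\epsilon\in\FF_q^\times$, changes $z_A(j,T)$ to $z_A(j,\epsilon^{-j}T)$. In these examples there is thus a zero of absolute value one for every choice of sign. It is essential that $\zeta_A$ is a sum over all ideals, since the sum over the principal ideals alone is $1$ in both cases.
\end{Rem}

\section{An exceptional exponent}

In this section we prove Theorem \ref{MainExceptional}. We evaluate the sum over each ideal class with Moore determinants, a method that goes back to Carlitz, and we add the results using the group law. For related formulas on elliptic curves, see \cite{GP}.

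\begin{Notation}
Let $X$ be the elliptic curve $w^2+w=x^3$ over $\FF_4$, with origin $\infty$ and Frobenius $\phi$. Let $\pi=x/w$ and $\tau=x^4+x$. We identify the ideal classes with the nine points $c\in X(\FF_4)$: the point $\infty$ is the principal class, and $c\neq\infty$ is the class of its maximal ideal $\fp_c$. We set $\Sigma_m=\sum_{\deg I=m}[I]^{-3}$, so that $v(S_m(-3))=v(\Sigma_m)-3m$.
\end{Notation}

The tangent line at an affine point $R=(\alpha,\beta)$ is $\ell_R=w+\alpha^2x+\beta^2$. It satisfies
\[
\ell_R(\ell_R+1)=(x+\alpha)^2(x+\alpha^4),\qquad\Div\ell_R=2(R)+(\phi R)-3(\infty).
\]
In particular, $\ell_c=[\fp_c]^3$ for $c\neq\infty$. We put $\ell_\infty=1$.

Let $a_1,\ldots,a_{n+1}\in\LL$ be linearly independent over $\FF_4$, and let $\Delta_n=\det(a_l^{4^{i-1}})_{1\leq i,l\leq n}$. Let $V$ be the span of $a_1,\ldots,a_n$. Then
\begin{equation}\label{EqMoore}
\sum_{u\in V}(a_{n+1}+u)^{-k}=\big(\Delta_n^4/\Delta_{n+1}\big)^k\qquad\text{for }1\leq k\leq4 .
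\end{equation}
Indeed, $\Phi(Y)=\prod_{u\in V}(Y+u)$ is $\FF_4$-linear. By Moore's formula, its linear coefficient is $\Delta_n^3$ and $\Phi(a_{n+1})=\Delta_{n+1}/\Delta_n$. We obtain \eqref{EqMoore} by expanding
\[
\sum_{u\in V}\frac1{a_{n+1}+Y+u}=\frac{\Delta_n^3}{\Phi(a_{n+1})+\Phi(Y)}
\]
modulo $Y^4$.

We write $\Delta_{c,n}$ for the determinant attached to $a_{c,1},\ldots,a_{c,n}$. Let $\xi=(x,w)\in X(K)$ be the generic point, and let
\[
\xi_n=\xi+\phi\xi+\cdots+\phi^{n-1}\xi .
\]
These points lie in the formal group of $X$ over $K_\infty$. For the parameter $z=x/w$, we have $z(\phi^i\xi)=\pi^{4^i}$, and so $z(\xi_n)\equiv\pi\pmod{\pi^2}$.

\begin{Lemma}\label{MooreRatio}
For $n\geq1$, we have $\Delta_{c,n}^3=\Delta_{\infty,n}^3\,\ell_c(\xi_n)$.
\end{Lemma}
\begin{proof}
We may assume that $c\neq\infty$. The functions $b_l=a_{c,l}/[\fp_c]$, for $l\leq n$, form a basis of the Riemann--Roch space of $(c)+(n-1)(\infty)$. The $a_{\infty,l}$ form a basis of that of $n(\infty)$. By Abel's theorem, applied in each variable, the function $\det(b_l(P_i))$ on $X^n$ has divisor
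\[
\sum_{i<i'}\{P_i=P_{i'}\}+\Big\{\sum_iP_i=c\Big\}-\sum_i\big(\{P_i=c\}+(n-1)\{P_i=\infty\}\big).
\]
The same formula with $c=\infty$ gives the divisor of $\det(a_{\infty,l}(P_i))$. Hence, the functions
\[
\frac{\det(b_l(P_i))^3}{\det(a_{\infty,l}(P_i))^3}\prod_i\ell_c(P_i)
\qquad\text{and}\qquad\ell_c\Big(\sum_iP_i\Big)
\]
agree up to a factor in $\FF_4^\times$. Setting $P_i=\phi^{i-1}\xi$ proves the lemma up to this factor. In each Moore determinant, the diagonal product is the unique term of largest degree. Both sides are therefore monic, and the factor is $1$.
\end{proof}

\begin{Lemma}\label{PointSum}
For affine points $P$ and $R$ with $R\notin X(\FF_4)$,
\[
\sum_{c\neq\infty}\frac1{\ell_c(R)}=\frac1{\tau(R)^3},\qquad
\sum_{c\in X(\FF_4)}\frac{\ell_c(P)^4}{\ell_c(R)}=\frac{\ell_R(P)^4}{\tau(R)^3}.
\]
\end{Lemma}
\begin{proof}
For $c=(\alpha,\beta)$, we have $\ell_{-c}=\ell_c+1$, so $\ell_c^{-1}+\ell_{-c}^{-1}=(x+\alpha)^{-3}$. We apply \eqref{EqMoore} to $1,x$, and we use $\alpha^2=x^2+(x+\alpha)^2$. This gives
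\[
\sum_{c\neq\infty}\frac1{\ell_c}=\frac1{\tau^3},\qquad
\sum_{c\neq\infty}\frac{\alpha^2}{\ell_c}=\frac{x^2}{\tau^3}+\frac1\tau=\frac{x^8}{\tau^3}.
\]
Write $P=(x_1,w_1)$ and $R=(x_2,w_2)$. For $c\neq\infty$,
\[
\ell_c(P)^4=\ell_c(R)+(w_1^4+w_2)+\alpha^2(x_1^4+x_2).
\]
The second sum in the statement is then
\[
1+\frac{w_1^4+w_2+x_2^8(x_1^4+x_2)}{\tau(R)^3}.
\]
On $X$ we have $\tau^3+w+x^9=w^8$, so this equals $(w_1+x_2^2x_1+w_2^2)^4/\tau(R)^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainExceptional}]
By Lemma \ref{PointSum}, $\Sigma_1=\tau^{-3}$, which has valuation $24$. Let $n\geq1$ and $R=\xi_{n+1}$. By \eqref{EqMoore} and Lemmas \ref{MooreRatio} and \ref{PointSum},
\[
\Sigma_{n+1}=\Big(\frac{\Delta_{\infty,n}^4}{\Delta_{\infty,n+1}}\Big)^3\cdot\frac{\ell_R(\xi_n)^4}{\tau(R)^3}.
\]
Since $\deg\Delta_{\infty,n}=\sum_{l=2}^nl\,4^{l-1}$, the first factor has valuation $4^{n+1}+8$.

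Write $R=(\alpha,\beta)$. Then $v(\alpha)=-2$, $v(\beta)=-3$ and $v(\tau(R))=-8$. On the formal group, $1/w=s(z)=z^3+\cdots\in\FF_2[[z]]$, and
\[
\ell_R=\beta^2w\,\big(s(z)+\alpha^2\beta^{-2}z+\beta^{-2}\big).
\]
The last factor has Weierstrass degree three. It is therefore a unit times
\[
(z-z(R))^2(z-z(\phi R)).
\]
As $R-\xi_n=\phi^n\xi$, we have $v(z(\xi_n)-z(R))=4^n$. In addition, $v(z(\xi_n)-z(\phi R))=1$. Thus, $v(\ell_R(\xi_n))=-6-3+2\cdot4^n+1$, and
\[
v(\Sigma_{n+1})=(4^{n+1}+8)+4(2\cdot4^n-8)+24=3\cdot4^{n+1}.
\]
We obtain $v(S_1(-3))=21$, and $v(S_m(-3))=3\cdot4^m-3m$ for $m\geq2$. The successive differences are $21,21,141,\ldots$. They are nondecreasing, so they are the slopes.

For the affine line, \eqref{EqMoore} with $a_l=\pi^{1-l}$ gives $v(S^0_m(-3))=3(4+\cdots+4^m)-3m$. Hence, $\nu_m(-3)=3\cdot4^m-3$.
\end{proof}

\begin{Rem}
In this example all slopes after the first two are simple. Theorem \ref{MainExceptional} is thus consistent with Goss's Riemann hypothesis at $y=-3$.
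\end{Rem}

\begin{thebibliography}{KMU23}

\bibitem[And00]{Anderson}
G.~W. Anderson, \emph{An elementary approach to $L$-functions mod $p$}, J. Number Theory \textbf{80} (2000), 291--303.

\bibitem[B\"oc13]{Bockle}
G.~B\"ockle, \emph{The distribution of the zeros of the Goss zeta-function for $A=\FF_2[x,y]/(y^2+y+x^3+x+1)$}, Math. Z. \textbf{275} (2013), 835--861.

\bibitem[DV96]{DV}
J.~Diaz-Vargas, \emph{Riemann hypothesis for $\FF_p[T]$}, J. Number Theory \textbf{59} (1996), 313--318.

\bibitem[DL03]{DL}
I.~Duursma and H.-S. Lee, \emph{Tate pairing implementation for hyperelliptic curves $y^2=x^p-x+d$}, ASIACRYPT 2003, Lecture Notes in Comput. Sci. \textbf{2894}, Springer, 2003, 111--123.

\bibitem[Gos96]{GossBook}
D.~Goss, \emph{Basic structures of function field arithmetic}, Ergeb. Math. Grenzgeb. (3) \textbf{35}, Springer, 1996.

\bibitem[Gos00]{GossRH}
D.~Goss, \emph{A Riemann hypothesis for characteristic $p$ $L$-functions}, J. Number Theory \textbf{82} (2000), 299--322.

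\bibitem[Gos06]{GossZeroes}
D.~Goss, \emph{Zeroes of $L$-series in characteristic $p$}, arXiv:math/0601717.

\bibitem[GP16]{GP}
N.~Green and M.~A. Papanikolas, \emph{Special $L$-values and shtuka functions for Drinfeld modules on elliptic curves}, arXiv:1607.04211.

\bibitem[HS55]{HS}
E.~Hewitt and L.~J. Savage, \emph{Symmetric measures on Cartesian products}, Trans. Amer. Math. Soc. \textbf{80} (1955), 470--501.

\bibitem[KMU23]{KMU}
J.~Kramer-Miller and J.~Upton, \emph{Zeros of the Goss zeta function}, arXiv:2312.01264.

\bibitem[LH26]{LuoHu}
J.~Luo and S.~Hu, \emph{Newton polygons and exceptional zeros of Pellarin $L$-series}, arXiv:2612.34748.

\bibitem[Qiu]{Qiu}
Y.~Qiu, \emph{On the zero distribution of special values of Goss zeta functions}, Ph.D. thesis, Universit\"at Heidelberg.

\bibitem[She98]{Sheats}
J.~T. Sheats, \emph{The Riemann hypothesis for the Goss zeta function for $\FF_q[T]$}, J. Number Theory \textbf{71} (1998), 121--157.

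\bibitem[Tha95]{Thakur}
D.~S. Thakur, \emph{On characteristic $p$ zeta functions}, Compositio Math. \textbf{99} (1995), 231--247.

\bibitem[Wan96]{Wan}
D.~Wan, \emph{On the Riemann hypothesis for the characteristic $p$ zeta function}, J. Number Theory \textbf{58} (1996), 196--212.

\end{thebibliography}

\end{document}
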